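# The Iwasawa main conjecture for triple products and adjoint twists of modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be an eigenform of level one, and let $g,h$ be newforms of the same squarefree level. Under mild conditions, we prove the Iwasawa main conjecture for the triple product of their Hida families, as an integral equality of ideals, at all but finitely many ordinary primes. We prove the same for $f\otimes\mathrm{ad}^0(g)$. We deduce the $p$-part of the Bloch–Kato formula for central values and a converse theorem for diagonal cycles. The proof rests on congruences for a product of two singular theta series on $\mathrm{SO}(6,2)$.

## 1. Introduction

Alonso, Castella and Rivero [ACR2] bound the Selmer group of $\mathrm{ad}^0(g)$ twisted by a CM form. They obtain one divisibility in the main conjecture, after inverting $p$ and up to a Katz $p$-adic $L$-function. Their Euler system comes from diagonal cycles. It requires a CM factor, and it bounds Selmer groups only from above.

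Here we prove both divisibilities, integrally, for triple products and adjoint twists in which no form has CM.

### 1.1. The set-up

Let $f\in S_k(\mathrm{SL}_2(\mathbb Z))$, $g\in S_l(\Gamma_0(N))$ and $h\in S_m(\Gamma_0(N))$ be newforms, with $N>1$ squarefree. We assume
$$l,m\ge4,\qquad k\ge|l-m|+6,\qquad a_r(f)^2\ne4r^{k-1}\ \text{ for all primes } r\mid N.\tag{1.1}$$
The last condition is automatic unless $\sqrt r$ lies in the Hecke field of $f$. The weights may be balanced. We consider two cases:

- **(I)** $h$ is not a Galois conjugate of $g$;
- **(II)** $h=g$ and $L(f,k/2)\neq0$.

Fix $\mathbb C\simeq\overline{\mathbb Q}_p$, and let $\mathfrak P$ be the resulting prime of the field of coefficients. We call $\mathfrak P$ *ordinary* if $a_p(f)a_p(g)a_p(h)$ is a unit. When $k\in\{l+m-2,l+m\}$ we also require $a_p(f)\not\equiv a_p(g)a_p(h)$. Let $\mathcal O$ be the ring of integers of a large finite extension of $\mathbb Q_p$.

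For almost all ordinary $\mathfrak P$, the Hida families $\mathbf f,\mathbf g,\mathbf h$ are defined over their weight algebras. Put $\Lambda=\mathcal O[[X_1,X_2,X_3]]$ in case (I). In case (II) take $\mathbf h=\mathbf g$ and $\Lambda=\mathcal O[[X_1,X_2]]$. Let $\rho,\rho_g,\rho_h$ be the Galois representations of the families, twisted so that their determinant is the cyclotomic character $\epsilon$. Let $\rho^-$ be the ordinary quotient of $\rho$ at $p$, and set
$$\sigma=\rho_g\otimes\rho_h(-1),\qquad T=\rho\otimes\sigma,\qquad T^-=\rho^-\otimes\sigma .$$
The unbalanced Selmer group is
$$\mathrm{Sel}(T)=\ker\big(H^1(\mathbb Z[1/Np],T\otimes\Lambda^\vee)\to H^1(\mathbb Q_p,T^-\otimes\Lambda^\vee)\big).$$
The local cohomology at $r\mid N$ vanishes for the primes $\mathfrak P$ that we consider. A non-torsion module has characteristic ideal $0$ by convention.

### 1.2. The main conjecture

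Let $\mathscr L_p\in\Lambda$ be the $\mathbf f$-unbalanced $p$-adic $L$-function of [DR] and [Hs], recalled in §3. Its square interpolates central triple product $L$-values.

**Theorem A.** *In case (I), for all but finitely many ordinary $\mathfrak P$,*
$$\mathrm{Char}_\Lambda\big(\mathrm{Sel}(T)^\vee\big)=(\mathscr L_p^2).$$

**Theorem B.** *In case (II), for all but finitely many ordinary $\mathfrak P$,*
$$\mathrm{Char}_\Lambda\big(\mathrm{Sel}(\rho\otimes\mathrm{ad}^0\rho_g)^\vee\big)=(\mathscr L_p^2).$$

More precisely, these equalities hold whenever the residual conditions (H1)–(H6) below hold. Theorem B is the non-CM counterpart of [ACR2, Thm. D], with an equality in place of a divisibility.

We do not treat CM forms $f$, or the weights $(2,2,2)$ as a starting point. We also recall that ordinary primes are expected to have density one, but in higher weight are not known to be infinite in number.

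### 1.3. Applications

Let $(k',l',m')\equiv(k,l,m)\pmod{2(p-1)}$ be positive weights, with $l'=m'$ in case (II). Let $f',g',h'$ be the corresponding newforms and $T'$ the specialization of $T$. Put $V'=T'[1/p]$ and $c=(k'+l'+m'-2)/2$. Let $\mathfrak P$ be as in Theorem A or B.

**Theorem C.** *If $k'\ge l'+m'$, then*
$$\mathrm{length}_{\mathcal O}\,H^1_f(\mathbb Q,V'/T')=\mathrm{ord}_{\mathcal O}\left(\frac{(c-1)!\,(c-l')!\,(c-m')!\,(k'-c-1)!\;L(f'\otimes g'\otimes h',c)}{\pi^{2k'}\langle f',f'\rangle^2}\right).$$
*In particular, the Selmer group is finite if and only if the central value is nonzero.*

**Theorem D.** *Suppose that $(k',l',m')$ is balanced and that $\mathscr L_p\ne0$. If $H^1_f(\mathbb Q,V')$ is one-dimensional, then it is spanned by a diagonal class. The hypothesis $\mathscr L_p\neq0$ is automatic if a generator has nonzero image in $H^1(\mathbb Q_p,V'^-)$.*

### 1.4. The method and earlier work

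Upper bounds for triple product Selmer groups are proved in [ACR1], [ACR2] when one form has CM, and in [Li], [Wa] in weight two. We know of no earlier proof of the opposite divisibility for three non-CM forms.

We follow the method of Ribet, as developed in [SU] and [BC1]. The group $\mathrm{SO}(6,2)$ has two quaternionic unitary structures, and hence two kinds of singular theta series. We multiply the series of the first kind attached to $g$ by the series of the second kind attached to $h$. The constant term of the product is $gh$. Its $f$-component is therefore cuspidal modulo $\mathscr L_p$, and has Galois parameter $\rho\oplus\sigma\oplus\rho(-1)$. The construction was suggested by Kim's singular form on $E_7$ [Ki] and the dual pair $\mathrm{SL}_2^3\times\mathrm{Spin}_8$ (see [We], [YW]), but we use no exceptional group.

This shows only that $\mathscr L_p$ divides a power of the algebraic $L$-function. We prove the same statement in tame deformations of $\mathbf f$. Comparing multiplicities along the zeros of auxiliary Euler factors then forces equality. Diagonal classes enter this argument only to handle a parity question.

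The passage to a limit over auxiliary primes goes back to [TW]. Tame variables, and theta lifts whose constant term is a period, are both used in OpenAI's converse theorem for elliptic curves; see [BT]. Extracting Selmer structure from analytic elements at auxiliary primes is in the spirit of Kurihara [Ku].

Through [CZ1], [CZ2] and [Sh] we use Arthur's classification. Its remaining inputs are the subject of [AGIKMS] and [HD].

### 1.5. Outline of the paper

Sections 2 and 3 introduce the two sides of the conjecture in tame families. Section 4 constructs the theta series, §5 proves the weak divisibility, and §6 turns it into an equality. We verify the hypotheses in §7 and deduce the applications in §8.

## 2. Galois representations and Selmer groups

Write $\mathbb F$ for the residue field, $\mathfrak m$ for maximal ideals, and a bar for reduction. Frobenius elements are arithmetic. Fix a finite set $S$ of primes containing those dividing $N$.

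- **(H1)** We have $p>k+l+m$ and $p\notin S$. The three forms are ordinary and residually irreducible, and $\bar T|_{G_{\mathbb Q_p}}$ has no trivial constituent.
- **(H2)** For $r\in S$ we have $r^i\ne1$ in $\mathbb F$ for $1\le i\le8$. A chosen eigenvalue $\alpha_r$ of $\bar\rho(\mathrm{Fr}_r)$ satisfies $\alpha_r^2\ne r^i$ for $|i|\le2$, and $\alpha_rr^i$ is not an eigenvalue of $\bar\sigma(\mathrm{Fr}_r)$ for $|i|\le1$.
- **(H3)** None of $f,g,h$ is congruent to another newform of the same weight and of level dividing its own.

By (H2), $T$ has no local cohomology at $r\in S$.

### 2.1. Tame deformations

Let $Q$ be a finite set of primes $q\equiv1\pmod p$ outside $S$. Each comes with an eigenvalue $\alpha_q$ of $\bar\rho(\mathrm{Fr}_q)$ such that $\alpha_q^4\ne1$. Each also comes with a surjection $\chi_q:\mathbb Z_q^\times\to\Delta_q$ onto a nontrivial cyclic $p$-group, with generator $1+t_q$. Put
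$$\Sigma=S\cup Q\cup\{p\},\qquad\Lambda_Q=\Lambda\Big[\prod_q\Delta_q\Big],\qquad\tau=\prod_qt_q .$$

Let $\chi_p:\mathbb Z_p^\times\to\mathcal O[[X_1]]^\times$ be the universal deformation of $z\mapsto z^{k/2-2}$. We regard $\chi=\chi_p\prod\chi_q$ as a character of $\mathbb Z_\Sigma^\times=\prod_{v\in\Sigma}\mathbb Z_v^\times$, and as a Galois character with $\chi(\mathrm{Fr}_v)=\chi(v)$. For $q\in Q$, choose $\mathrm{Fr}_q$ in the kernel of $\chi_q$ and put $\chi(q)=\chi(\mathrm{Fr}_q)$.

Consider $p$-adic elliptic modular forms over $\Lambda_Q$ with weight-character $z^4\chi(z)^2$ and any $\Gamma_0$-level supported on $S\cup Q$. Let $e_f$ be the idempotent on whose image:

- the residual representation is $\bar\rho\otimes\bar\chi\bar\epsilon$;
- $U_p$ is invertible;
- $U_v$ has residual eigenvalue $\chi(v)v\alpha_v$, for $v\in S\cup Q$.

The image of $e_f$ is free of rank one, spanned by a normalized eigenform. Indeed, the localized Hecke algebra is free over $\Lambda_Q$, by Hida theory and [TW]. Its rank is one by (H3), since at $v\in S\cup Q$ the Frobenius eigenvalues are distinct and the level-raising congruence fails. Put
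$$\lambda_Q(F)=a_1(e_fF).$$

We keep the notation $\rho$ for the representation of this eigenform twisted by $(\chi\epsilon)^{-1}$, and $T$ for $\rho\otimes\sigma$. For $v\in\Sigma$, the local representation $\rho|_{G_{\mathbb Q_v}}$ has a quotient character $\delta_v$. The character $\delta_v\chi\epsilon$ is unramified and sends $\mathrm{Fr}_v$ to the eigenvalue of $U_v$. For $v\neq p$, this quotient is a direct summand. Define
$$\mathcal E_q=\det\big(1-(\delta_q^{-1}\otimes\sigma)(\mathrm{Fr}_q)\big).$$

### 2.2. Selmer complexes

Put
$$C_Q=\mathrm{Cone}\Big(R\Gamma(G_{\mathbb Q,\Sigma},T)\to\bigoplus_{v\in Q\cup\{p\}}R\Gamma(\mathbb Q_v,\delta_v\otimes\sigma)\Big)[-1].$$
We write $\sim$ for equality up to a unit.

**Lemma 2.1.**

1. *The complex $C_Q$ is represented by an alternating matrix, in degrees $1$ and $2$. In particular its determinant $D_Q$ is a square.*
2. *For $q\in Q$ we have $D_Q\sim\mathcal E_q^2D_{Q\setminus q}$ modulo $t_q$.*
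3. *Let $Z$ be a finite $\Lambda_Q$-module. Then $\tau^2D_Q$ kills every class in $H^1(G_{\mathbb Q,\Sigma},T\otimes Z)$ with zero image in $H^1(\mathbb Q_p,T^-\otimes Z)$.*

*Proof.* (1) The residual complex has no cohomology in degrees $0$ and $3$, and has Euler characteristic zero. So a minimal model is a square matrix $d$ in degrees $1,2$. The module $T$ is symplectic and the local conditions are Lagrangian. Nekovář's duality [Ne, §§6.3, 6.6] gives a perfect pairing on the model, which we may symmetrize since $p$ is odd. For $x,y$ of degree one it satisfies $\langle x,dy\rangle=\langle dx,y\rangle=-\langle y,dx\rangle$.

(2) Modulo $t_q$, write $T=T_q^+\oplus T_q^-$ at $q$, with $T_q^-=\delta_q\otimes\sigma$. The local conditions defining $C_Q$ and $C_{Q\setminus q}$ are $R\Gamma(\mathbb Q_q,T_q^+)$ and $R\Gamma(\mathbb F_q,T)$. Let $C'$ be defined by the condition $R\Gamma(\mathbb F_q,T_q^+)$. There are triangles
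$$C'\to C_Q\to R\Gamma(\mathbb F_q,T_q^+(-1))[-1],\qquad R\Gamma(\mathbb F_q,T_q^-)[-1]\to C'\to C_{Q\setminus q}.$$
All terms are square matrices in degrees $1,2$, so determinants multiply. Each local term has determinant $\sim\mathcal E_q$.

(3) By inflation–restriction, $t_q^2$ kills $H^1(\mathbb Q_q,T_q^-\otimes Z)$. Thus $\tau^2$ times the class comes from $H^1(C_Q\otimes Z)$, which $D_Q$ kills. ∎

By (H1) and duality, $\mathrm{Sel}(T)^\vee=H^2(C_\emptyset)$. Its characteristic ideal is $(D_\emptyset)$.

We also use $C_Q^{\rm bal}$ and $D_Q^{\rm bal}$. They are defined by the balanced submodule at $p$, spanned by the tensors with at least two factors in the ordinary lines. Parts (1) and (2) of the lemma hold for them with the same proof.

## 3. The $p$-adic $L$-function

Let $g^\circ=\sum_{p\nmid n}a_n^\circ\mathsf q^n$ be the twist of $\mathbf g$ with $a_v^\circ=\mathrm{tr}\,\rho_g(\mathrm{Fr}_v)$ for $v\nmid Np$. Define $h^\circ$ in the same way, and let $g^\circ_\chi=\sum\chi(n)a_n^\circ\mathsf q^n$. Then $\mathscr L_p$ is the coefficient of $\mathbf f$ in the ordinary projection of
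$$\mathrm{Tr}_{N/1}(g^\circ_{\chi_p}h^\circ).$$

For $k'\ge l'+m'$, the interpolation formula ([DR, §4], [Hs, Thm. A]) gives
$$\mathscr L_p(k',l',m')^2\sim\frac{(c-1)!\,(c-l')!\,(c-m')!\,(k'-c-1)!\;L(f'\otimes g'\otimes h',c)}{\pi^{2k'}\langle f',f'\rangle^2}.\tag{3.1}$$
Here the modified Euler factors at $p$ are units by (H1). The constants at $r\mid N$ are units by (H2), and the congruence number is a unit by (H3).

For general $Q$, remove from $g_\chi^\circ$ and $h^\circ$ all terms whose index is not prime to $\Sigma$. Let $\mathcal G$ be the product of the resulting series, and put $L_Q=\lambda_Q(\mathcal G)$.

**Lemma 3.1.** *We have $L_\emptyset\sim\mathscr L_p$, and $L_Q\sim\mathcal E_qL_{Q\setminus q}$ modulo $t_q$.*

*Proof.* Work modulo $t_q$. Let $F,F'$ be the two factors before depletion at $q$, with Hecke polynomials $1-aX+bX^2$ and $1-a'X+b'X^2$. Let $u$ be the eigenvalue of $U_q$, and let $V$ be the operator $\mathsf q\mapsto\mathsf q^q$. Then $\lambda_QU_q=u\lambda_Q$ and $\lambda_QV=u^{-1}\lambda_Q$.

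Put $x_i=\lambda_Q(V^iF\cdot F')$ and $y=\lambda_Q(F\cdot VF')$. The identity $U_q(VF\cdot F')=F\cdot U_qF'$ and its variants give
$$ux_1=a'x_0-b'y,\qquad uy=ax_0-bx_1,\qquad ux_2=a'x_1-b'u^{-1}x_0 .$$
Once $F$ is depleted, depleting $F'$ does not change $U_q$ of the product. Solving these equations gives
$$L_Q=x_0-ax_1+bx_2=\frac{\mathcal E_q\,x_0}{1-\delta_q(\mathrm{Fr}_q)^{-2}},\qquad x_0=\frac{L_{Q\setminus q}}{1-q\,\delta_q(\mathrm{Fr}_q)^{-2}} .$$
The second equality is the decomposition of an eigenform into its two stabilizations. The denominators are units.

The same computation applies at $r\in S$ with $r\nmid N$, where all factors are units by (H2).

At $r\mid N$, depletion contributes a factor $1\pm\alpha_r^{-1}$. The $\mathbf f$-component of the undepleted product is an Atkin–Lehner eigenvector. On the normalized eigenvector, both $\lambda_\emptyset$ and the trace are residually products of powers of $r$, $1\pm\alpha_r$, $1\pm r/\alpha_r$ and $1-r/\alpha_r^2$. These are nonzero by (H2). ∎

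## 4. Construction of the theta series

### 4.1. The group

Let $B$ be the quaternion algebra ramified at $\infty$ and at one prime dividing $N$. Fix a maximal order $O_B$, and put $[B]=B^\times\backslash B_f^\times/\mathbb A_f^\times$.

Let $W=B^2$ with its standard positive Hermitian form. Let $J$ be the space of Hermitian endomorphisms of $W$. The determinant is a quadratic form of signature $(1,5)$ on $J$. Its nonzero isotropic positive semidefinite vectors are the $ww^*$, and $\mathrm{tr}(ww^*)=\langle w,w\rangle$. The map
$$\iota(y)=\mathrm{tr}(y)-y$$
is an isometry of $J$ of determinant $-1$.

A *frame* is an $\widehat O_B$-lattice $\mathcal L\subset W_f$, self-dual outside $\Sigma$, together with a basis at each $v\in\Sigma$ in which $\langle w,w\rangle=\mathrm{tr}(\bar w_1w_2)$. Given a frame, let $\mathcal J$ be the lattice spanned by the $ww^*$ with $w\in\mathcal L$. Let $u$ be the linear form on $J_\Sigma$ with $u(ww^*)=\mathrm{Nrd}(w_1)$. Then $1\in\mathcal J$, $u(1)=0$ and $u\circ\iota=-u$.

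Let $G$ be the special orthogonal group of the sum of $J$ and a hyperbolic plane. Let $P$ be the stabilizer of an isotropic line $\langle e_0\rangle$ in that plane. Its Levi factor is $\mathbb G_m\times\mathrm{SO}(J)$, and its radical $N_P$ is isomorphic to $J$. Let $P'$ be the stabilizer of a rational isotropic plane $\Pi_0\ni e_0$. Its Levi factor is $\mathrm{GL}_2\times\mathrm{SO}(B)$.

A holomorphic form on $G$, translated by $\mu\in\mathrm{SO}(J)(\mathbb A_f)$, has Fourier coefficients $a(y,\mu)$ indexed by positive semidefinite $y\in J$.

Besides scalar forms we use *vector forms of weight $j$*. These have weight $j+5$ for $\mathrm{SO}(2)$, and take values in $\mathrm{Sym}^2$ of a half-spin representation of $\mathrm{SO}(J)$. Their infinitesimal character is $(j+2,3,2,\pm1)$. We use them only because this is regular on $\mathrm{GL}_8$ for large $j$. A form is *integral* if its coefficients are $p$-integral whenever $\mu_p$ preserves $\mathcal J_p$.

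Suppose now that $\chi$ is specialized to $z\mapsto\eta(z)z_p$, with $\eta$ of finite order. A form has *type $\eta$* if it is spherical outside $\Sigma$ and satisfies the following, for a fixed large exponent $c_0$.

- For $v\in S\cup\{p\}$, the elements of $G(\mathbb Z_v)$ lying in $\mathbb G_mN_P$ modulo $v^{c_0}$ act through $\eta$ on $\mathbb G_m$.
- For $q\in Q$, the stabilizer modulo $q^{c_0}$ of the isotropic plane $\Pi=\langle e_0,u\rangle$ acts through $\eta\circ\det_\Pi$. Here $J$ is identified with its dual.

On vector forms of weight $j$ and type $\eta$, the usual coset decompositions give the following operators on coefficients, for $y\in\mu\mathcal J$:
$$\begin{aligned}
\mathsf T_q&:\ q^{-1-j}\chi(q)^{-1}a(qy,\mu)+q^{-2}\sum_\nu a(y,\mu\nu)+q^{1+j}\chi(q)\,a(y/q,\mu)&&(q\notin\Sigma),\\
\mathsf U_v&:\ a(vy,\mu)&&(v\in S\cup\{p\}),\\
\mathsf U_q&:\ \chi(q)\sum_{\zeta\in O_B/q}a(qy,\mu\nu_\zeta)&&(q\in Q).
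\end{aligned}\tag{4.1}$$
Here $\nu\mathcal J$ runs over the $q$-neighbours of $\mathcal J$. The isometry $\nu_\zeta$ is $q$ times the map induced by $(w_1,w_2)\mapsto(w_1/q,\,w_2+\zeta w_1/q)$.

The eigenvalue of $\mathsf T_q$ is the trace of the standard Satake parameter. Up to scalars, $\mathsf U_v$ and $\mathsf U_q$ are the contracting operators for the stabilizers of $\langle e_0\rangle$ and of $\Pi$. All these operators preserve integrality.

### 4.2. Two singular forms

The adjoint group of $G$ is also that of the connected similitude group $\mathrm{GU}_{2,2}(B)$. Theta lifting from $B^\times$ therefore produces holomorphic forms on $G$.

Let $\varphi$ be a smooth function on $[B]$, spherical outside $S\cup\{p\}$. Outside $\Sigma$, use the characteristic function of $\mathcal L$. At $v\in\Sigma$, take a small open normal subgroup $K\subset O_{B,v}^\times$. For $\kappa\in O_{B,v}^\times/K$, lift $\varphi(\,\cdot\,\kappa^{-1})$ using the Schwartz function $\eta(\mathrm{Nrd}\,\kappa)1_{\kappa K}(w_1)1_{O_B}(w_2)$. Then sum over $\kappa$.

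This gives a scalar form $\theta(\varphi,\eta)$ of weight $2$. Unfolding the integral over the norm one group shows that its coefficients vanish unless $y=ww^*$, $\mu^{-1}y\in\mathcal J$ and $u(\mu^{-1}y)\in\mathbb Z_\Sigma^\times$. In that case
$$a(y,\mu)=\eta\big(u(\mu^{-1}y)\big)\,(T_d\varphi)\big(x(y,\mu)\big).\tag{4.2}$$
Here $d$ is the content of $\mu^{-1}y$ in $\mathcal J$. To define $x=x(y,\mu)\in B_f^\times$, lift $\mu$ up to scalars to $\tilde\mu\in\mathrm{GL}(W_f)$. Require that $\tilde\mu^{-1}wx$ generate the intersection of its $B_f$-line with $\mathcal L$, and have first coordinate $1$ at $\Sigma$.

The form has type $\eta$. At $q\in Q$ this holds because it is a combination of translates of the spherical lift by the centre of the unipotent radical of $\mathrm{Stab}(\Pi)$. That stabilizer acts on this centre by $\det_\Pi$.

If $\varphi$ has weight $4$, with values in $\mathrm{Sym}^2\otimes\det^{-1}$, we insert the harmonic polynomial $\mathrm{Sym}^2(w)$ in (4.2). The lift is integral if the $p$-adic avatar $x\mapsto x_p^{-1}\varphi(x)$ is integral. Let $\varphi_0$ be the first coordinate of that avatar. For $\mu_p=1$, the first coordinate of $a(y,\mu)$ is given by (4.2) with $(\varphi_0,\chi)$ in place of $(\varphi,\eta)$.

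Let $\theta^\iota$ denote the conjugate of a lift by $\iota$. Its coefficients are $a(\iota y,\iota\mu\iota)$. For $g'$ of weight $4$ and $h'$ of weight $2$, put
$$\Theta(g'\otimes h')=\theta(g',\eta)\,\theta^\iota(h',1),$$
and extend linearly. This is a vector form of weight $0$ and type $\eta$.

### 4.3. Degenerate coefficients

Let $y$ be isotropic and primitive in $\mu\mathcal J$. Let $b_{y,\mu}(g'\otimes h')$ be the product of the $(y,\mu)$-coefficients of the two factors of $\Theta$. We say that $F$ has *boundary value* $\beta=\sum\beta_d\mathsf q^d$ if
$$a_F(dy,\mu)=b_{y,\mu}(\beta_d)\qquad\text{for all }y,\mu,d.$$
By (4.2), $\Theta(\xi)$ has boundary value $\mathbf G\xi$, where
$$\mathbf G=\Big(\sum_{(d,\Sigma)=1}\chi(d)T_d\,\mathsf q^d\Big)\otimes\Big(\sum_{(d,\Sigma)=1}T_d\,\mathsf q^d\Big).$$

**Lemma 4.1.** *Suppose that $F$ has weight $j$, and that its boundary value is an elliptic modular form of weight $j+6$ and character $\eta^2$. Then $\mathsf T_q$, $\mathsf U_v$ and $\mathsf U_q$ act on the boundary value by*
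$$(q^{-1-j}+q^{-2})\chi(q)^{-1}T_q^{\rm ell}+q^{-1}T_q\otimes T_q,\qquad U_v,\qquad U_q^2,$$
*where $T_q^{\rm ell}$ is the elliptic Hecke operator.*

*Proof.* In one neighbour of $\mu\mathcal J$ the vector $y/q$ is primitive, and in $q^4$ neighbours $qy$ is primitive. In the remaining $q(q+1)^2$ neighbours, $y$ stays primitive. These induce each neighbour of the lattice in $y^\perp/y\simeq M_2(\mathbb Q_q)$ exactly $q$ times, and so contribute $q\,T_q\otimes T_q$. Substituting in (4.1) gives the first formula.

The second formula is clear. For the third, only the term in which $\zeta$ is congruent to the slope $w_2w_1^{-1}$ of $\mu^{-1}y$ contributes. In that lattice $y/q$ is primitive. ∎

### 4.4. A nondegenerate coefficient

For a continuous function $\varphi$ on $[B]$, smooth at $S$ and spherical outside $S\cup\{p\}$, put
$$\vartheta(\varphi)=\sum_{y=ww^*\in\mathcal J,\ u(y)\in\mathbb Z_\Sigma^\times}\chi(u(y))\,(T_d\varphi)(x(y,1))\,\mathsf q^{\mathrm{tr}\,y}.$$
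For classical data, this is the restriction of the theta lift to scalar matrices in the tube domain. By continuity it is a $p$-adic modular form of weight-character $z^4\chi^2$, also for the universal $\chi$.

Let $\mathfrak c(F)$ be the first coordinate of $a_F(1,1)$.

**Proposition 4.2.** *Let $\xi=\sum g_i\otimes h_i$ and $\varphi=\sum(g_i)_0h_i$. Let $q$ range over a finite set of odd primes outside $\Sigma$. Then*
$$\mathfrak c\Big(\prod_q(\mathsf T_q-q^{-1}T_q\otimes T_q)\prod_{v\in\Sigma}\mathsf U_v^{i_v}\,\Theta(\xi)\Big)=a_1\Big(\prod_q\frac{q+1}{q^2\chi(q)}T^{\rm ell}_q\prod_{v\in\Sigma}U_v^{i'_v}\,\vartheta(\varphi)\Big).$$
*Here $T_q\otimes T_q$ acts on $\xi$. We put $i'_v=2i_v$ for $v\in Q$, and $i'_v=i_v$ otherwise.*

*Proof.* The decompositions of a positive scalar $n\in J$ into two isotropic vectors are
$$n=ny+\iota(ny),\qquad y\text{ isotropic},\quad\mathrm{tr}\,y=1.$$
If $\mu$ commutes with $\iota$, the two factors of $\Theta$ are therefore evaluated at the same point $x(y,\mu)$. Both sides of the formula are sums over $y$. We compare the terms for each $y$, one prime at a time.

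At $v\in S\cup\{p\}$ they agree by definition.

At $q\in Q$, the $\zeta$-term of $\mathsf U_q^i$ selects those $y$ for which $q^{2i}u(y)$ is a unit and the slope is congruent to $\zeta$ modulo $q^i$. The slope of $1-y$ differs from that of $y$ by $u(y)^{-1}$, so the second factor imposes the same condition. The point $x$ changes only by a scalar. Summing over $\zeta$ gives the terms of $U_q^{2i}$.

Let $q\notin\Sigma$. The neighbours containing $1$ come from the neighbours of the trace zero lattice, so they have representatives commuting with $\iota$. Only $y\in q^{-1}\mathcal J_q$ contribute.

If $y\notin\mathcal J_q$, exactly one of these neighbours contains $y$, and it gives the same point $x$. The contribution of $y$ to $\mathsf T_q$ is $(q^{-1}+q^{-2})\varphi(x)$.

If $y\in\mathcal J_q$, then $\mathcal J_q=\langle y,1-y\rangle\perp M_2(\mathbb Z_q)$. The neighbours containing both $1$ and $y$ come from the $(q+1)^2$ neighbours of the second summand. They move $x$ to each of its $q+1$ neighbours, $q+1$ times. The contribution is
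$$q^{-1}\sum_i(T_q(g_i)_0)(x)\,(T_qh_i)(x)+q^{-2}(q+1)(T_q\varphi)(x).$$
The first term is removed by $q^{-1}T_q\otimes T_q$.

In both cases, what remains is $(q+1)q^{-2}\chi(q)^{-1}$ times the term of $\vartheta(\varphi)$ indexed by $qy$. ∎

### 4.5. The remaining hypotheses

- **(H4)** There is a tensor $\boldsymbol\xi=\sum g_i\otimes h_i$ of continuous functions $[B]\to\Lambda$, smooth at $S$ and spherical outside $S\cup\{p\}$. The $g_i$ and $h_i$ have Hecke eigenvalues $\mathrm{tr}\,\rho_g$ and $\mathrm{tr}\,\rho_h$. The function $\varphi=\sum g_ih_i$ is an eigenform modulo $\mathfrak m$, with representation $\bar\rho'$. For some frame, $\lambda_\emptyset(\vartheta(\varphi))$ is a unit.
- **(H5)** The joint image of $G_{\mathbb Q(\mu_{p^\infty})}$ under $\bar\rho,\bar\rho_g,\bar\rho_h,\bar\rho'$ contains $\mathrm{SL}_2(\mathbb F_p)^3$, acting on the first three representations through its three factors. On this subgroup, $\bar\rho'$ is trivial or isomorphic to $\bar\rho_g$ or $\bar\rho_h$. In case (II) the last two factors are identified.
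- **(H6)** In case (II), the ordinary Selmer group of $\bar\rho$ vanishes.

We assume (H1)–(H6) through §6. We also require that $\alpha_q$ is not an eigenvalue of $\bar\rho'(\mathrm{Fr}_q)$, for $q\in Q$.

**Lemma 4.3.** *For some frame, $\lambda_Q(\vartheta(\varphi))$ is a unit.*

*Proof.* Work modulo $\mathfrak m$ and add one prime $q$ at a time. Let $\vartheta'$ be the part of the previous series $\vartheta$ indexed by those $y$ that are primitive at $q$. By (4.2),
$$\vartheta'=\big(1-\chi(q)\,\mathrm{tr}\,\bar\rho'(\mathrm{Fr}_q)\,V+\chi(q)^2qV^2\big)\vartheta .$$
Hence $\lambda_Q(\vartheta')$ is a nonzero multiple of $\det(1-\alpha_q^{-1}\bar\rho'(\mathrm{Fr}_q))$, and so is nonzero.

A primitive isotropic $y$ with $q\mid\mathrm{tr}\,y$ defines a Lagrangian plane in $\mathbb F_q^4$. A frame at $q$ defines another, and $u(y)$ is a unit exactly when the two are transverse. Each Lagrangian is transverse to $q^3$ others. Summing $\lambda_Q$ of the new series over the Lagrangians gives $q^3\lambda_Q(\vartheta')\ne0$. ∎

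## 5. Congruences with cusp forms

**Theorem 5.1.** *There is an integer $M$, bounded in terms of $\#Q$, such that $L_Q$ divides $(\tau D_Q)^M$ in $\Lambda_Q$.*

It suffices to prove this modulo $\mathfrak m^n$ for every $n$. We may enlarge $\mathcal O$ in doing so.

Choose a reduced finite flat quotient $R$ of $\Lambda_Q$, with kernel in $\mathfrak m^n$, over which $\chi(z)=\eta(z)z_p$ with $\eta$ of finite order. Let $\mathcal S_g$ and $\mathcal S_h$ be the lattices of integral forms on $[B]$ of weights $4$ and $2$, localized at $\bar\rho_g$ and $\bar\rho_h$. We take their level at $S\cup\{p\}$ sufficiently deep. The coefficient systems are then trivial modulo $p^n$. So there is
$$\xi\in\mathcal S:=\mathcal S_g\otimes\mathcal S_h\otimes R$$
whose avatar is $(\boldsymbol\xi,0,0)$ modulo $\mathfrak m^n$.

### 5.1. Removing the constant term

**Lemma 5.2.** *For suitable arbitrarily large $j\equiv0\pmod{2(p-1)p^n}$, there are integral scalar forms $H,A$ on $G$, of weight $j$ and trivial type, with the following properties.*

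1. *We have $H\equiv1\pmod{p^n}$. The constant terms of $H$ along $P'$ all equal $H_1=E_{p-1}^{j/(p-1)}$.*
2. *On the boundary curves containing a ray $(y,\mu)$ with $y$ primitive and $u(\mu^{-1}y)$ a unit, $A$ restricts to a fixed cusp form $A_1$ of $\Gamma_0$-level supported on $S\cup Q$. It vanishes on the other boundary curves.*
3. *We have $\lambda_Q(\bar{\mathcal G}\bar A_1)\ne0$.*

*Proof.* We first find $\bar A_1$. The series $\bar{\mathcal G}$ is a nonzero mod $p$ modular form. On the ordinary locus of the modular curve, $U_p$ is the Cartier operator. Let $z$ be a local parameter and $a>0$. For large $i$, the operator $U_p^i$ maps the ideal $(z^a)$ onto the unit ideal away from the cusps, and onto $(z)$ at a cusp.

The ordinary locus is affine. Hence the stabilized form $\bar f$ equals $U_p^i(\bar{\mathcal G}\bar A_1)$ for some function $\bar A_1$ vanishing at the cusps. After multiplication by a high power of the Hasse invariant, $\bar A_1$ lifts to a cusp form $A_1$. This gives (3).

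Use the level of §4.1, made hyperspecial at $p$ and enlarged at $r\in S$ to contain $P(\mathbb Z_r)$. Forms on $G$ are forms on $\mathrm{GSpin}$ with trivial central character. We may make the level neat at a prime of $S$ and average at the end, since the index is prime to $p$ by (H2).

By [MP, §5.2], the minimal compactification has a projective integral model with ample Hodge bundle. Its boundary $\partial$ is a union of modular curves meeting at the zero-dimensional cusps. The completed local rings at those cusps are rings of invariant Fourier expansions, in which the positive definite terms define $\partial$. Thus a section of weight $j$ on $\partial$ is a collection of integral elliptic forms with matching constant terms. By Serre vanishing, it extends to the whole model when $j$ is large and sufficiently divisible.

On the curves in (2), the level preserves the line $\langle e_0\rangle\subset\Pi_0$ modulo $v^{c_0}$ for each $v\in S\cup Q$. So we may place $A_1$ on these curves and zero on the others. This gives $A$.

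For $H$, lift a power of the Hasse invariant, whose Fourier expansion is $1$. On $\partial$, this lift differs from a power of $E_{p-1}$ by $p$ times a section. Extend that section and correct the lift by it. Then take a $p^n$-th power. ∎

Let $\mathcal M$ be the finite $R$-module of integral vector forms of weight $j$ and type $\eta$. Let $\mathcal H$ be the polynomial $R$-algebra on the operators (4.1). It acts on $\mathcal M$, and on boundary values by Lemma 4.1. It also acts on the forms of §2.1 modulo $\mathfrak m^n$, by
$$\mathsf T_q\mapsto\frac{q+1}{q^2\chi(q)}T_q^{\rm ell}+\mathrm{tr}\,\sigma(\mathrm{Fr}_q),\qquad\mathsf U_v\mapsto U_v,\qquad\mathsf U_q\mapsto U_q^2 .$$
On the image of $e_f$ it acts by a character $\omega$, with
$$\omega(\mathsf T_q)=\mathrm{tr}\big(\rho\oplus\sigma\oplus\rho(-1)\big)(\mathrm{Fr}_q).$$

The $\mathsf T_q$ take finitely many values on the sum of $\mathcal M/\mathfrak m^n$ and the finite module generated by $\vartheta(\varphi)$. Discard $q=2$ and the finitely many primes whose value is taken only finitely often. Every monomial in the remaining $\mathsf T_q$ can then be replaced by a squarefree one. Hence Proposition 4.2 gives
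$$\mathfrak c\big(t(\Theta(\xi)H)\big)\equiv a_1(t\,\vartheta(\varphi))\pmod{\mathfrak m^n}\qquad(t\in\mathcal H).\tag{5.1}$$

Let $e$ be the idempotent belonging to the maximal ideal $\ker\bar\omega$. On boundary values it acts as $e_f$, in weight $j+6$. This follows from Brauer–Nesbitt and the condition $\alpha_q^4\neq1$.

The boundary values of $e(\Theta(\xi')H)$ and $e(\Theta(\xi')A)$ are therefore one and the same eigenform, multiplied by $L_H\xi'$ and by $L_A\xi'$. Here
$$L_H=a_1(e_f(\mathbf GH_1)),\qquad L_A=a_1(e_f(\mathbf GA_1))$$
lie in the local Hecke algebra of $\mathcal S$. By Lemma 5.2, $L_A$ is a unit and $L_H\xi\equiv L_Q\xi\pmod{\mathfrak m^n}$. The form
$$F=e\big(\Theta(\xi)H-\Theta(L_HL_A^{-1}\xi)A\big)$$
has boundary value zero. By (5.1) it satisfies
$$\mathfrak c(tF)\equiv\omega(t)\,\lambda_Q(\vartheta(\varphi))\pmod{(L_Q,\mathfrak m^n)}.\tag{5.2}$$
We use the frame of Lemma 4.3, so the last factor is a unit.

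For $v\in S\cup\{p\}$, an eigenvalue $u$ of $\mathsf U_v$ corresponds to the exponent
$$\delta=\mathrm{unr}(u)\,\chi^{-1}\epsilon^{-1-j}\tag{5.3}$$
of the normalized Jacquet module along $P$. At $p$ we mean the Weil character attached to $\delta$. On $e\mathcal M$, the character (5.3) lifts $\bar\delta_v$.

For $q\in Q$, the operator $\mathsf U_q$ lowers the level and is invertible on $e\mathcal M$. So the forms in $e\mathcal M$ transform by $\eta\circ\det_\Pi$ under the whole parahoric subgroup stabilizing $\Pi$ modulo $q$.

**Lemma 5.3.** *The form $\tau F$ is cuspidal.*

*Proof.* Fix $R\to\overline{\mathbb Q}_p$ such that $\eta_q\ne1$ for all $q\in Q$. The constant term of a theta lift along $P'$ is its Eichler–Shimizu lift. The constant terms of $H$ and $A$ are constant on $\mathrm{SO}(B)$.

It follows that the constant term of $F$ lies in a finite sum of representations $\mathrm{Ind}_{P'}^G(\pi_1|\det|^s\otimes\pi_2)$. Here $\pi_1$ has weight $j+6$ and trivial central character. The representation $\pi_2$ comes from eigenforms in $\mathcal S_g$ and $\mathcal S_h$, and so is unramified at $Q$. Since $F=eF$, the representation $\pi_1$ is cuspidal and congruent to $f$ up to the prescribed twist.

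Let $q\in Q$. A double coset for $P'$ and the parahoric subgroup determines a filtration $\Pi\cap\Pi_0\subset\Pi\cap\Pi_0^\perp\subset\Pi$ modulo $q$. Call its graded dimensions $a,b,c$. If $b>0$, the type requires $\pi_2$ to be ramified. The units in the centre of $\mathrm{GL}_2$ act by $\eta_q^{a-c}$, so the type also requires $a=c$. The constant term is therefore supported on the coset with $a=c=1$. This is the coset of the rays on which $u$ is a unit.

Let $v\in S\cup\{p\}$, and filter the induced representation by $P'\backslash G/P$. The closed orbit consists of the lines inside $\Pi_0$, and gives the exponents belonging to $\rho$. The other orbits give the exponents belonging to $\sigma$ and to $\rho(-1)$. For $v\in S$ these do not lift $\bar\delta_v$, by (H2). For $v=p$ their $\mathsf U_p$-eigenvalues have valuation at least $j-1>0$. So restriction to the closed orbit is injective on the $e$-part.

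The constant term is thus determined by the degenerate coefficients $a_F(y,\mu)$, which vanish. ∎

### 5.2. Galois representations

**Proposition 5.4.** *Let $\pi$ be a cuspidal representation contributing to $\tau F$. There is a semisimple orthogonal representation $r_\pi$ of $G_{\mathbb Q,\Sigma}$, of dimension $8$, whose Frobenius traces are the eigenvalues of the $\mathsf T_q$. It is pure of weight zero, with Hodge–Tate weights $\pm1,\pm2,\pm3,\pm(j+2)$. Moreover:*

1. *At $p$ it has a quotient character of extreme Hodge–Tate weight lifting $\bar\delta_p$.*
2. *At $r\in S$, inertia fixes the eigenline of $\mathrm{Fr}_r$ whose eigenvalue lifts $\alpha_r/r$.*
3. *At $q\in Q$, every inertia element $\gamma$ satisfies $(\gamma-\chi(\gamma))(\gamma-\chi(\gamma)^{-1})(\gamma-1)^4=0$.*

*Proof.* We use the following results.

- The representation $\pi$ has a weak transfer $\psi=\boxplus_i\,\Pi_i[d_i]$ to $\mathrm{GL}_8$, with the same infinitesimal character ([CZ2, Thm. 2.1], [Sh]). If all $d_i=1$, then $\pi_v$ has $L$-parameter $\psi_v$ at every place [CZ2, §2.3].
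- Regular self-dual cuspidal representations that are algebraic up to twist are tempered. Their Galois representations satisfy local–global compatibility at all finite places [Ca] and have the expected sign [BC2].
- The local correspondence for even orthogonal groups preserves the standard $\gamma$-factors [CZ1]. These are multiplicative [LR] and stable under highly ramified twists [RS].

The first two results give $r_\pi$, with reduction $\bar\rho\oplus\bar\sigma\oplus\bar\rho(-1)$.

The global functional equations and stability show that $\pi_v$ and $\psi_v$ have the same $\gamma$-factors under all character twists. Their zeros and poles determine the one-dimensional constituents of a semisimplified parameter. By multiplicativity, the exponents (5.3) and their inverses are constituents of the Weil representation of $r_\pi$.

At $p$, the operator $\mathsf U_p$ has unit eigenvalue, so these two constituents have the extreme slopes. Weak admissibility and self-duality give (1).

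Suppose that some $d_i>1$. By the shape of the reduction, $\Pi_i[d_i]$ then reduces to $\bar\rho\oplus\bar\rho(-1)$. By (H1) it contains the character in (1). This is impossible, since $j+2$ is not adjacent to another Hodge–Tate weight. Thus all $d_i=1$. So $r_\pi$ is pure and orthogonal, and $\pi_v$ is tempered at every finite place.

For (2), inertia at $r$ is residually unipotent. By (H2), a nontrivial tame character of $p$-power order has more than eight Frobenius conjugates. So inertia is unipotent on $r_\pi$.

The residual eigenvalues $\alpha_r/r$ and $\alpha_r$ are simple, and $\alpha_rr$ does not occur. Suppose that monodromy is nonzero on the line in (2). Then $\delta$ is the end of a monodromy chain of length at least two. Purity gives $|\delta(\mathrm{Fr}_r)|>1$. But Casselman's criterion for the tempered $\pi_r$ gives $|\delta(\mathrm{Fr}_r)|\le1$.

For (3), the type shows that the Jacquet module of $\pi_q$ along $\mathrm{Stab}(\Pi)$ has a subquotient $\pi_1\otimes\pi_2$ of the following kind. The factor $\pi_2$ is spherical, and $\pi_1$ is a twist of a spherical representation by a character extending $\eta_q$. So $\gamma$ has the eigenvalues $\chi(\gamma)^{\pm1}$ twice each, and $1$ four times.

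Suppose that monodromy is nonzero on a ramified part. Its two characters are then $\nu|\cdot|^{\pm1/2}$ with $\nu$ unitary, and $\pi_1=\nu\circ\det$. The exponent of this character violates Casselman's criterion. ∎

### 5.3. Proof of Theorem 5.1

Let $\mathbb T$ be the reduced local $R$-algebra generated by the $\mathsf T_q$ acting on the cusp form $\tau F$. Put
$$\mathfrak a=\{x\in R:\tau x\in(L_Q,\mathfrak m^n)\}.$$
We may assume $\mathfrak a\ne R$. By (5.2), $\omega$ induces a surjection $\mathbb T\to R/\mathfrak a$. Call its kernel $I$.

Put $\rho_1=\rho$, $\rho_2=\rho(-1)$ and $\rho_3=\sigma$. In case (II), replace $\sigma$ by its summands $\rho_3=\mathrm{ad}^0\rho_g$ and $\rho_4=1$. The reductions are absolutely irreducible and distinct.

We recall what [BC1, §§1.4–1.5] gives in this situation. The image of $\mathbb T[G_{\mathbb Q,\Sigma}]$ in $\prod_\pi\mathrm{End}(r_\pi)$ is a generalized matrix algebra $\mathcal A$, with idempotents $e_i$. Its entries are fractional ideals $A_{ii'}$, with $A_{ii'}A_{i'i}\subset I$ for $i\ne i'$. Put
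$$Z_i=A_{1i}\Big/\Big(IA_{1i}+\sum_{i'\neq1,i}A_{1i'}A_{i'i}\Big)\qquad(i\ne1).$$
There is an extension of $\mathcal A$-modules
$$0\to\rho\otimes Z_i\to\mathcal V_i\to\rho_i\otimes R/\mathfrak a\to0 .$$
An element of $R$ that kills its class kills $Z_i$, because $e_1\mathcal Ae_i$ acts as zero on a split extension.

*The condition at $p$.* By (H1), $\bar\delta_p$ occurs just once in the residual representation at $p$. Lift its primitive idempotent to $e_\delta\in\mathcal O[[G_{\mathbb Q_p}]]$. Proposition 5.4(1) gives $e_\delta\gamma(1-e_\delta)=0$ in $\mathcal A$, for all $\gamma\in G_{\mathbb Q_p}$. Hence the push-out of $\mathcal V_i$ along $\rho\to\delta_p$ splits at $p$. By Lemma 2.1(3), $\tau^2D_Q$ kills $Z_i$ for $i\ge3$.

*The module $Z_2$.* Choose the idempotents so that the anti-involution $\gamma^*=\gamma^{-1}$ interchanges $e_1$ and $e_2$ [BC1, §1.8]. Each $r_\pi$ is orthogonal. So $*$ acts on $e_1\mathcal Ae_2\simeq\mathbb T^2\otimes\mathbb T^2\otimes A_{12}$ by exchanging the first two factors.

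The relation $\gamma\gamma^*=1$ now shows that the cocycle of $\mathcal V_2$ takes values in $\wedge^2\rho\otimes Z_2$. Its class is therefore an element
$$\kappa\in H^1(G_{\mathbb Q,\Sigma},Z_2(1))=\mathbb Z[1/\Sigma]^\times\otimes Z_2 .$$
We examine it locally.

- It is trivial at $p$. This follows from the splitting above, since the kernel of $\bar\rho(-1)\to\bar\delta_p(-1)$ is not isomorphic to $\bar\delta_p$.
- It is unramified at $S$, by Proposition 5.4(2).
- At $q\in Q$, apply Proposition 5.4(3) to a generator $\gamma$ of tame inertia. The derivative of that polynomial at $\chi(\gamma)$ is $\sim t_q^5$, and it kills $\kappa(\gamma)$.

Thus $\tau^5\kappa$ lies in $p^{\mathbb Z}\otimes Z_2$ and is trivial at $p$. It is therefore zero, and $\tau^5Z_2=0$.

*Conclusion.* Put $z=\tau^5D_Q$ and $\mathcal N=\bigoplus_{i\ne1}A_{1i}$. The element $z$ kills every $Z_i$. A product of entries along a path with a repeated index lies in $I\mathcal N$. There are at most four indices, so $z^3\mathcal N\subset I\mathcal N$.

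The $\mathbb T$-module $\mathcal N$ is faithful. Otherwise some $r_\pi$ has a two-dimensional summand lifting $\bar\rho$. By purity and Proposition 5.4(1), its Hodge–Tate weights are $\pm(j+2)$. Its dual lifts $\bar\rho(-1)$, and so is another summand with the same weights. This contradicts regularity.

Finally, $A_{ii'}$ modulo products through other indices needs at most $\dim H^1(G_{\mathbb Q,\Sigma},\mathrm{Hom}(\bar\rho_{i'},\bar\rho_i))$ generators. So $\mathcal N$ has $M'$ generators, with $M'$ bounded in terms of $\#Q$. The determinant trick gives $z^{3M'}\in I$. Hence $\tau z^{3M'}\in(L_Q,\mathfrak m^n)$. ∎

## 6. The main conjecture

### 6.1. Choice of primes

Let $F_n$ be the field cut out by $\bar\rho,\bar\rho_g,\bar\rho_h,\bar\rho'$ and $\mu_{p^n}$. Let $a$ generate $\mathbb F_p^\times$, and put $d_a=\mathrm{diag}(a,a^{-1})$. Using (H5), define elements of $\mathrm{Gal}(F_n/\mathbb Q)$ by
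$$s_0=(d_a^2,d_a,d_a),\qquad s_1=(d_a^2,1,1).$$

For a prime $q$ with Frobenius $s_0$ or $s_1$, take $\alpha_q=a^2$ and $\#\Delta_q=p^n$. These data satisfy our requirements on $Q$. For Frobenius $s_1$, the factor $\mathcal E_q$ is a unit. For Frobenius $s_0$, exactly one of its four linear factors is a non-unit, and $H^1_{\rm ur}(\mathbb Q_q,\bar T)$ has dimension two.

**Lemma 6.1.** *Suppose that $\overline{\mathrm{Sel}}=H^1(C_\emptyset\otimes\mathbb F)$ has even dimension $2d$. For every $n$ there are pairwise disjoint sets $Q_1,Q_2$ of $d$ primes with Frobenius $s_0$, and $P_1,P_2$ of $2d$ primes with Frobenius $s_1$, with the following properties for $i=1,2$.*

1. *The map $\overline{\mathrm{Sel}}\to\bigoplus_{q\in Q_i}H^1_{\rm ur}(\mathbb Q_q,\bar T)$ is an isomorphism.*
2. *With $Q_0=Q_1\cup Q_2$, the matrix $(\partial\mathcal E_q/\partial t_{q'})_{q\in Q_0,\,q'\in P_i}$ is invertible modulo $\mathfrak m$.*

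*Proof.* (1) By (H6), the Selmer classes take values in an absolutely irreducible summand of $\bar T$, which contains all the fixed vectors of $s_0$. A central element acts on it by $-1$. So restriction to $G_{F_n}$ is injective.

Take two independent classes. Their joint values on $G_{F_n}$ form an $\mathbb F_p$-space that spans the square of this summand over $\mathbb F$. Evaluate both classes at $\gamma s_0$, with $\gamma\in G_{F_n}$, and project to $\bar T/(s_0-1)\bar T$. The resulting determinant is a nonzero polynomial of degree two in the values at $\gamma$. Since $p>2$, it is nonzero for some $\gamma$. Chebotarev's theorem gives a prime that lowers the dimension of the kernel by two. Repeat.

(2) By (H3) and the ordinary $R=\mathbb T$ theorem ([Wi], [TW]), the Selmer group of $\mathrm{ad}^0\bar\rho$ for ordinary deformations of fixed weight is zero. Its dual Selmer group has the same dimension. So for each $q\in Q_0$ there is a dual class $d_q\in H^1(\mathbb Q,\mathrm{ad}^0\bar\rho(1))$ that is ramified at $q$ and satisfies the dual conditions elsewhere. These classes are independent.

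They remain independent on $G_{F_n}$. Indeed, the normal closure of the first factor in (H5) is a group $\mathrm{SL}_2(\mathbb F')$, whose $H^0$ and $H^1$ on $\mathrm{ad}^0$ vanish. As in (1), we can choose $P_i$ so that the diagonal components of the $d_q(\mathrm{Fr}_{q'})$ form an invertible matrix.

The derivative of $\rho$ with respect to $t_{q'}$ is a class $c_{q'}\in H^1(\mathbb Q,\mathrm{ad}^0\bar\rho)$. It is ramified at $q'$ and satisfies the Selmer conditions elsewhere. Since $\sigma$ does not depend on $t_{q'}$, the derivative $\partial\mathcal E_q/\partial t_{q'}$ is a nonzero multiple of the diagonal component of $c_{q'}(\mathrm{Fr}_q)$. Global reciprocity for $c_{q'}\cup d_q$ identifies the two matrices, up to nonzero row and column factors. ∎

### 6.2. Passage to the limit

Put $Q=Q_0\cup P_1\cup P_2$, and identify these index sets as $n$ varies. For $Q'\subset Q$, let $R_{Q'}=\Lambda[[t_q:q\in Q']]$.

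Lift to these compact rings the elements $L_{Q'}$, $\mathcal E_q$, $D_{Q'}$ and its square root. Lift also the units and quotients occurring in Lemma 2.1, Lemma 3.1 and Theorem 5.1. Pass to a subsequence along which they all converge. The kernels of $R_{Q'}\to\Lambda_{Q'}$ tend to zero. So, keeping the same names for the limits, we have
$$L_{Q'}\mid(\tau_{Q'}D_{Q'})^M,\qquad L_{Q'}\bmod t_q\sim\mathcal E_qL_{Q'\setminus q},\qquad D_{Q'}\bmod t_q\sim\mathcal E_q^2D_{Q'\setminus q},\tag{6.1}$$
where $\tau_{Q'}=\prod_{q\in Q'}t_q$.

Suppose that $Q'$ contains $P_1$ or $P_2$. By Lemma 6.1(2), the following elements are part of a regular system of parameters of $R_{Q'}$: the parameters of $\Lambda$, the $t_q$ for $q\in Q'\cap Q_0$, and the $\mathcal E_q$ for $q\in Q_0$.

**Lemma 6.2.** *Let $Q'=Q_i\cup P_{i'}$. Define $R_{Q'}\to\mathbb F[[t]]$ by killing $\mathfrak m_\Lambda$ and all $\mathcal E_q$ with $q\in Q_0$, and sending $t_q$ to $t$ for $q\in Q_i$. Then the image of $D_{Q'}$ is $\sim t^{2d}$.*

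*Proof.* Work over $\mathbb F[t]/t^{2d+1}$, at a large finite level $n$. At $q\in Q_i$ we have
$$T=\psi\oplus\psi^{-1}\oplus(\text{acyclic}),$$
where $\psi(\mathrm{Fr}_q)=1$ and $\psi$ sends a generator of inertia to $1+t$. Each $R\Gamma(\mathbb Q_q,\psi^{\pm1})$ is a Koszul complex $K\oplus K[-1]$, where $K$ is multiplication by $t$ in degrees $0,1$.

Our local condition is $K\oplus K[-1]$ for one character and zero for the other. Compare it with the *transverse* condition, which is $K$ for both. As in Lemma 2.1(2), the determinants differ by $t^2$ for each prime.

It remains to see that the residual transverse Selmer group vanishes. By Lemma 6.1(1) and global duality, relaxing the conditions at $Q_i$ does not enlarge $\overline{\mathrm{Sel}}$. So a transverse class is also unramified at $Q_i$. It is then locally zero there, and hence zero by Lemma 6.1(1). ∎

### 6.3. The equality

**Theorem 6.3.** *Assume (H1)–(H6). Then $\mathscr L_p^2\sim D_\emptyset$ in $\Lambda$.*

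*Proof.* Suppose first that $\dim\overline{\mathrm{Sel}}=2d$. Write $D_Q=\mathrm{Pf}^2$ in the regular local ring $R_Q$, and let $\mathrm{ord}$ denote the $\mathfrak m$-adic order. Specializing to $Q_1\cup P_1$ and using (6.1) and Lemma 6.2 gives
$$\mathrm{ord}(\mathrm{Pf})\le2d.\tag{6.2}$$

Let $q\in Q$, and specialize to a set $Q_i\cup P_{i'}$ not containing $q$. This shows that $D_{Q\setminus q}\ne0$. If $q\in Q_0$, it also shows that the prime element $\mathcal E_q$ does not divide $D_{Q\setminus q}$. Nor does $\mathcal E_q$ divide any $t_{q'}$, since it remains nonzero modulo $t_{q'}$.

By (6.1), $L_{Q\setminus q}$ is therefore nonzero, and is prime to $\mathcal E_q$ when $q\in Q_0$. This has two consequences.

- No $t_q$ divides $L_Q$. So every prime factor of $L_Q$ divides $\mathrm{Pf}$.
- For $q\in Q_0$, the element $L_Q$ lies in the prime ideal $\mathfrak p_q=(t_q,\mathcal E_q)$, but not in $\mathfrak p_q^2$.

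Let $L'$ be the product of the distinct prime factors of $L_Q$ that lie in some $\mathfrak p_q$. The ideals $\mathfrak p_q$ are generated by disjoint pairs from a regular system of parameters. Hence
$$L'\in\bigcap_{q\in Q_0}\mathfrak p_q=\prod_{q\in Q_0}\mathfrak p_q\subset\mathfrak m^{2d}.$$
Since $L'$ divides $\mathrm{Pf}$, the bound (6.2) forces $L'\sim\mathrm{Pf}$.

Thus every prime factor of $L_Q$ lies in some $\mathfrak p_q$. It occurs only once, because $L_Q\notin\mathfrak p_q^2$. So $L_Q\sim\mathrm{Pf}$.

Now set $t_q=0$ for $q\in Q_0$, and cancel the nonzero factors $\mathcal E_q$. Then set the remaining $t_q$ equal to zero. This gives $L_\emptyset^2\sim D_\emptyset$.

Suppose next that $\dim\overline{\mathrm{Sel}}$ is odd. Then $D_\emptyset=0$ by Lemma 2.1(1), and we must show that $\mathscr L_p=0$.

By (H1), the balanced and unbalanced conditions are Lagrangians in $H^1(\mathbb Q_p,\bar T)$ that meet in codimension one. So the residual balanced Selmer group has even dimension [MR, Thm. 1.4]. Apply Lemmas 6.1 and 6.2 to that group. We obtain sets $Q$ for which $D_Q^{\rm bal}\ne0$ in the limit.

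The reciprocity law [BSV, Thm. A] says that an unbalanced $p$-adic $L$-function is the image, under a linear map, of a diagonal class in the balanced Selmer group. Apply it at finite level $n$, at a character of $\prod\Delta_q$ where $\tau\ne0$. If $L_Q$ is nonzero there, the diagonal class is non-torsion, and so $D_Q^{\rm bal}$ vanishes there.

Hence $\tau L_QD_Q^{\rm bal}=0$ for every $n$, and so also in the limit. As $R_Q$ is a domain, $L_Q=0$. By (6.1), $\mathscr L_p=0$. ∎

## 7. Verifying the hypotheses

The main point is (H4). We prove a nonvanishing statement in characteristic zero, with data independent of $p$, and then reduce it modulo $p$.

The Hecke polynomial of $f$ at $r$ has distinct roots for all but finitely many $r$. We add only such primes to $S$. Put $b=|l-m|$ and $s=(k-4-b)/2$. By (1.1), $s\ge1$.

### 7.1. A product on $B^\times$

Transfer $g$ and $h$ to vector-valued forms on $B^\times$. Let $[\ ,\ ]$ denote the projection $\mathrm{Sym}^{l-2}\otimes\mathrm{Sym}^{m-2}\to\mathrm{Sym}^b$.

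**Lemma 7.1.** *For suitable $S$, the span of the brackets of $B_S^\times$-translates of $g$ and $h$ contains a nonzero vector of an infinite-dimensional automorphic representation $\pi'$.*

*Proof.* Choose $r\nmid N$, and choose $x$ with $h(x)\ne0$. By strong approximation and Zariski density, the values of $g$ on $xB_r^\times$ span $\mathrm{Sym}^{l-2}$. So $(g',h')\mapsto[g'(x),h'(x)]$ is a nonzero pairing on the local representations at $r$.

If $b>0$, this gives a bracket with an infinite-dimensional component. If $b=0$ and all brackets factor through the reduced norm, then the pairing is $\mathrm{SL}_2(\mathbb Q_r)$-invariant and has finite rank. That is impossible for infinite-dimensional irreducible representations.

Finally, add to $S$ the prime $r$ and enough primes for their Hecke operators to separate the components of the chosen bracket. ∎

### 7.2. A nonzero theta lift

Let $\mathcal P$ be the space of $B^1$-equivariant harmonic polynomial maps $W_{\mathbb C}\to(\mathrm{Sym}^b)^\vee$ of degree $k-4$. It is the irreducible representation of $\mathrm U(W)_{\mathbb C}=\mathrm{Sp}_4$ of highest weight $(b+s,s)$. In a hyperbolic basis, a highest weight vector is
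$$P_0(w)=\mathrm{Nrd}(w_1)^s\cdot\big(\text{first row of }\mathrm{Sym}^b(w_1)\big).$$

Let $\Phi$ be a Schwartz function on $W_f$, let $P\in\mathcal P$, and let $\varphi\in\pi'$. Take $\Phi$ and $\varphi$ spherical outside $S$. The theta lift to $\mathrm{PGL}_2$ is the weight $k$ form
$$\vartheta(\Phi,P,\varphi)=\int_{B^1\backslash B^1_f}\sum_{w\in W}\Phi(wx)\,\langle P(w),\varphi(x)\rangle\,\mathsf q^{\langle w,w\rangle}\,dx .$$

Choose a root of the Hecke polynomial of $f$ at each $r\in S$. Let $\lambda_0$ be projection to the automorphic representation $\pi_f$, followed by the corresponding quotients of the Jacquet modules at $S$. On forms of $\Gamma_0$-level, $\lambda_0$ is the coefficient of the stabilized form $f$.

**Proposition 7.2.** *For some $P$ and $\varphi$, and some frame at $S$, the functional $\lambda_0$ is nonzero on the lift formed with the local data of §4.2 at $S$.*

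*Proof.* We first allow any $\Phi_S$. Write $W=B\oplus B$, and average over the norm one group of the second summand. We find that the span of the lifts contains the Rankin–Cohen brackets $[f_1,E]_s$. Here $f_1$ lies in the transfer of $\pi'$, and $E$ is a Siegel–Weil Eisenstein series of weight $2$ for $B$.

By the Rankin–Selberg method, pairing with $\pi_f$ gives a nonzero constant times $L^S(1,\pi_f\times\pi')$ times local integrals at $S$. The $L$-value lies on the edge of the critical strip, and is nonzero.

At split primes all sections occur, so the local integral can be made nonzero. At the ramified prime, the sections form the Steinberg submodule. If the integral vanished there, it would factor through the trivial quotient. It would then identify the unramified representation $\pi_{f,r}$ with a discrete series. So $\lambda_0\circ\vartheta\neq0$.

We now adjust $\Phi_r$ for each $r\in S$ in turn. Since $\lambda_0$ factors through the Jacquet module, it sees only the restriction of $\Phi_r$ to the cone $\langle w,w\rangle=0$.

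The element $\mathrm{diag}(z,z^{-1})$ acts on the Jacquet module of $\pi_{f,r}$ with absolute value $|z|$. It sends $\Phi_r(w)$ to $|z|^4\Phi_r(zw)$. So it acts by $|z|^4$ on the contribution of the origin.

When $B_r$ is split, the cone also contains the matrices of rank one. Their contribution factors through the Jacquet module of the tempered representation $\pi'_r$. There the absolute value is $|z|^4\cdot|z|^{-2}\cdot|z|^i$ with $i\in\{1,2\}$.

None of these equals $|z|$. So the functional is nonzero on functions supported on the open stratum of the cone.

Every point of the open stratum is the first vector of a hyperbolic basis. After rescaling, the sets $\{w_1\in K,\ w_2\in O_{B,r}\}$ attached to such bases give a neighbourhood basis of that point. So the functional is nonzero on the characteristic function of one of these sets, with $K$ small.

The terms of the sum over $\kappa$ in §4.2 are the translates of this datum by $(\mathrm{diag}(\mathrm{Nrd}\,\kappa,1),\kappa)$. The functional $\lambda_0$ takes the same value on all of them. ∎

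### 7.3. Reduction modulo $p$

**Proposition 7.3.** *With this $S$, hypotheses (H1)–(H6) hold for all but finitely many ordinary $\mathfrak P$.*

*Proof.* Condition (H3) excludes finitely many primes, and so does residual irreducibility.

For large $p$, the inertial weights show that $\bar T$ can have a trivial constituent at $p$ only if $k\in\{l+m-2,l+m\}$. In those cases our definition of ordinary excludes it. This gives (H1).

The conditions in (H2) hold in characteristic zero. Indeed, $|\alpha_r|=r^{1/2}$, the roots are distinct, and the absolute values of the eigenvalues of $\sigma(\mathrm{Fr}_r)$ are integral powers of $r$. So they hold modulo almost all $\mathfrak P$.

Condition (H6) follows from [Ka, Thm. 14.2]: if $L(f,k/2)\neq0$, the Selmer group of $f$ vanishes for almost all $\mathfrak P$.

For (H5), use the large image theorem for finitely many non-CM newforms, no two of which are conjugate up to twist [Lo, §3]. The weight of $\pi'$ differs from $k$. If $\pi'$ has CM, pass to commutators. If it is conjugate up to twist to $g$ or $h$, then $\bar\rho'$ is either independent of the others or agrees with $\bar\rho_g$ or $\bar\rho_h$ on $\mathrm{SL}_2(\mathbb F_p)$.

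It remains to prove (H4). Proposition 7.2 gives a nonzero linear form on $\mathcal P$, defined over a number field. For almost all $p$ its reduction is nonzero, and the reduction of $\mathcal P$ is irreducible under $\mathrm{Sp}_4(\mathbb F_p)$. So the linear form takes a unit value on $P_0$, for some hyperbolic basis of $\mathcal L_p$.

Since $s\ge1$, the terms with $p\mid u(y)$ vanish modulo $p$. Each other term is $u(y)^{k/2-2}(T_d\varphi_0)(x(y,1))$, where $\varphi_0$ is the first coordinate of the avatar of $\varphi$. Thus the classical lift is congruent to $\vartheta(\varphi_0)$. Also $U_p\equiv T_p$, so $\lambda_\emptyset(\vartheta(\varphi_0))$ is a unit.

By Lemma 7.1, $\varphi_0$ is an eigenform, and is a sum of products of coordinates of avatars of $S$-translates of $g$ and $h$. Modulo $p$, these coordinates are combinations of $\mathrm{GL}_2(\mathbb Z_p)$-translates of the highest weight coordinates. Since $l,m>2$, the highest weight coordinates are congruent to their ordinary projections. Hida's control theorem on $B^\times$ and (H3) lift those projections to $\Lambda$-valued eigenfunctions. This gives $\boldsymbol\xi$. ∎

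## 8. Applications

### 8.1. The Iwasawa main conjecture

*Proof of Theorems A and B.* Combine Theorem 6.3 with Proposition 7.3. In case (II) we have $T=(\rho\otimes\mathrm{ad}^0\rho_g)\oplus\rho$. The Selmer group of the second summand vanishes by (H6). ∎

### 8.2. The Bloch–Kato formula

*Proof of Theorem C.* The formation of $C_\emptyset$ commutes with specialization. For $k'\ge l'+m'$, the unbalanced submodule is the Panchishkin submodule. By (H1), all subquotients of $\bar T$ at $p$ have zero $H^0$ and $H^2$. So the unbalanced condition equals the Bloch–Kato condition, integrally.

Therefore $H^1_f(\mathbb Q,V'/T')^\vee$ is the cokernel of a square matrix with determinant $D_\emptyset(k',l',m')$. Now apply Theorem 6.3 and (3.1). ∎

### 8.3. Diagonal cycles

*Proof of Theorem D.* Let $\Lambda_x$ be the localization of $\Lambda$ at the given point $x$. The balanced Selmer group at $x$ is $H^1_f(\mathbb Q,V')$, which has dimension one. So $C^{\rm bal}_\emptyset\otimes\Lambda_x$ is represented by a $1\times1$ alternating matrix, that is, by zero. Its $H^1$ is free on one generator $z$, which specializes to a generator of $H^1_f(\mathbb Q,V')$.

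The balanced and unbalanced submodules at $p$ meet in rank three. Their quotients by the intersection are dual characters. The local $H^1$ of each is free of rank one over $\Lambda_x$. Let $\ell(z)\in\Lambda_x$ be the image of $z$ in the $H^1$ of the balanced quotient.

Compare both Selmer complexes with the complex defined by the intersection. This represents $C_\emptyset\otimes\Lambda_x$ by a triangular $2\times2$ matrix. Its diagonal entries are $\ell(z)$ and the dual of that map. Hence $D_\emptyset\sim\ell(z)^2$, and Theorem 6.3 gives
$$\mathscr L_p\sim\ell(z).$$
This proves the last assertion of the theorem.

Write the big diagonal class as $\kappa=yz$, with $y\in\Lambda_x$. By [BSV, Thm. A], $\mathscr L_p$ is a multiple of $\ell(\kappa)=y\,\ell(z)$. Since $\mathscr L_p\neq0$, the element $y$ is a unit. So the specialization of $\kappa$ at $x$ is nonzero. By [BSV, §8], that specialization is a multiple of a diagonal class of $(f',g',h')$. ∎
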